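\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,left=2.0cm,right=2.0cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{mathrsfs,amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[linkcolor=blue,citecolor=cyan,colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\DT}{\mathscr{D}_t}
\newcommand{\DV}{\mathscr{D}^v_t}
\newcommand{\divergence}{\nabla\cdot}
\newcommand{\parOmega}{\partial\Omega}
\newcommand{\mc}{\mathscr{A}}
\newcommand{\energy}{\mathscr{E}}
\newcommand{\Energy}{\mathfrak{E}}
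\newcommand{\defect}{\mathfrak{D}}
\newcommand{\rel}{\mathscr{R}}
\newcommand{\tilt}{\mathscr{T}}
\newcommand{\vol}{\mathscr{V}}
\newcommand{\flux}{\mathscr{F}}
\newcommand{\dd}{\bar d}
\newcommand{\step}[1]{\par\vspace{2mm}\noindent\textbf{#1}}

\begin{document}
\title[Weak--strong uniqueness and global solutions]{Weak--strong uniqueness, global finite-energy solutions, and singular limits for free-boundary ideal magnetohydrodynamics with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regular solutions of the three-dimensional incompressible free-boundary ideal magnetohydrodynamic (MHD) equations with surface tension can break down in finite time, for instance by self-intersection. We develop a global theory in the energy class, where the plasma occupies only a set of finite perimeter and the fields are only square integrable. The main result is weak--strong uniqueness: as long as a smooth solution without enclosed cavities exists, every dissipative solution with the same data coincides with it, and nearby data give nearby solutions. No viscosity, resistivity, or Taylor sign condition is needed, and the result appears to be new already for the Euler equations. We also construct global dissipative solutions, with arbitrarily small defect, for all finite-energy data. Hence every smooth solution continues past its first singularity. Finally, we prove that weak solutions of the viscous two-fluid problem converge at an explicit rate as the viscosity and the ambient density vanish. Without surface tension, uniqueness holds when the pressure is positive and can fail otherwise. The key tool is an interpolation inequality for sets of finite perimeter.
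\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns a plasma drop $\Omega_t\subset\R^3$ governed by the incompressible free-boundary ideal MHD equations
\begin{equation}\label{eq_MHD}
\begin{cases}
\DT u+\nabla p=h\cdot\nabla h,&\text{in }\Omega_t,\\
\DT h=h\cdot\nabla u,&\text{in }\Omega_t,\\
\divergence u=0,\quad \divergence h=0,&\text{in }\Omega_t,\\
u\cdot n=\mathscr{U},\quad h\cdot n=0,\quad p=\sigma\mc,&\text{on }\parOmega_t,\\
u(\cdot,0)=u_0,\quad h(\cdot,0)=h_0,&\text{in }\Omega_0.
\end{cases}
\end{equation}
The unknowns are the region $\Omega_t$, the velocity $u$, the magnetic field $h$, and the total pressure $p$. We write $\DT=\partial_t+u\cdot\nabla$. The boundary has outer unit normal $n$, normal velocity $\mathscr U$, and mean curvature $\mc$, the tangential divergence of $n$. The surface tension coefficient $\sigma$ is positive unless stated otherwise. For $h=0$, \eqref{eq_MHD} is the free-boundary Euler system of a capillary liquid drop.

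Luo and Yang \cite{LY1} showed that the free surface in \eqref{eq_MHD} can touch itself in finite time. As they point out, the condition $p=\sigma\mc$ then loses its classical meaning. Any global theory for large data must therefore admit solutions whose boundary is not an embedded surface. Such a theory has two tasks. It must produce solutions for all time, and it must show that they do not depart from the classical solution while the latter exists. The second task is the difficult one. A competitor of finite energy may shed droplets, open cavities, or grow fingers at arbitrarily small scales, and an ideal fluid has no dissipation with which to control it.

\subsection{Historical works}

\subsubsection{Regular solutions and their singularities}
With surface tension, local well-posedness was proved in \cite{CS07,SZ} for the Euler equations and in \cite{GLZ,LX} for MHD. Blow-up criteria in general domains appear in \cite{HY25,HLY,LY1}. Without surface tension the local theory rests on the Taylor sign condition \cite{HL,GW,IPTT2,HY26}. The uniqueness statements in this literature compare two solutions which both have a regular free surface. This includes the low-regularity theorems of \cite{IPTT1,IPTT2}, where both velocities are Lipschitz.

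Self-intersection singularities were constructed in \cite{CCFGG,CS14} for the Euler equations and in \cite{LY1} for \eqref{eq_MHD}. Cavity collapse is studied in \cite{LY2}. Global solutions are known near equilibrium for two-dimensional ideal interface problems \cite{CL,Cai} and for resistive ones \cite{WX1}.

\subsubsection{Weak solutions and weak--strong uniqueness}
For the Euler equations without boundary, the measure-valued solutions of DiPerna and Majda \cite{DM} and the dissipative solutions of Lions \cite{Lions} exist globally. When the energy inequality holds, they agree with the classical solution as long as it exists \cite{Lions,BDS}. Eiter and Lasarzik \cite{EL} gave a formulation by a single inequality, which covers ideal MHD on a fixed domain.

For two \emph{viscous} fluids with surface tension, Abels \cite{Abels} constructed global varifold solutions, and Fischer and Hensel \cite{FH} proved weak--strong uniqueness. The paper \cite{FH} is the closest to the present one, and we use its relative surface energy. Its argument controls the velocity error near the interface by the viscous dissipation, and so does not extend to ideal fluids. We know of no earlier weak--strong uniqueness theorem for an incompressible inviscid fluid with a free surface. Without surface tension, Liu, Pego, and Slep\v{c}ev \cite{LPS} constructed weak solutions made of countably many droplets.

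\subsubsection{Singular limits}
The inviscid limit for free-surface flows was established in \cite{MR,WX2}. The limit of vanishing ambient density was treated in \cite{CCS,Pu}; see also \cite{Lannes}. These works propagate high-order norms uniformly in the small parameters. When the surface tension vanishes together with the ambient density, they impose a relation between the two to control the Kelvin--Helmholtz instability.

\step{Main contributions.}
\begin{enumerate}[label={\rm(\roman*)},topsep=5pt,itemsep=2pt]
\item Smooth solutions of \eqref{eq_MHD} are unique and stable among all finite-energy dissipative solutions, with no restriction on the geometry or topology of the competitor (Theorem \ref{thm_main1}).
\item Dissipative solutions exist globally for all finite-energy data (Theorem \ref{thm_main2}). They continue every smooth solution past its first singularity.
\item The limits of vanishing viscosity and ambient density hold for weak solutions, with a rate, during the whole life of the smooth limiting flow. If the limiting pressure is positive, the surface tension may vanish too. No relation between the parameters is required (Theorem \ref{thm_main3}).
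\end{enumerate}

\subsection{Main results}
Integrals without a domain are taken over $\R^3$. We set $(\nabla\varphi)_{ij}=\partial_j\varphi_i$ and $a\otimes a':\nabla\varphi=a\cdot(\nabla\varphi)a'$. In $\norm{\nabla\varphi}_{L^\infty}$, matrices are measured in the operator norm.

A \emph{state} is a triple $U=(\chi,u,h)$ such that
\begin{equation*}
\chi\in BV(\R^3;\{0,1\}),\qquad u,h\in L^2(\R^3;\R^3),\qquad u=h=0\ \text{on }\{\chi=0\},\qquad \divergence h=0\ \text{in }\mathcal D'(\R^3).
\end{equation*}
The last condition contains both constraints on the magnetic field. The outer normal is defined by $\nabla\chi=-n|\nabla\chi|$. When $\sigma=0$ we only ask that $\chi\in L^1(\R^3;\{0,1\})$, and we omit all terms containing $\sigma$. The energy of a state, and its flux against vector fields $\varphi,\psi$, are
\begin{align*}
E(U)&\coloneqq\frac12\int\big(|u|^2+|h|^2\big)dx+\sigma\int d|\nabla\chi|,\\
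\flux(U;\varphi,\psi)&\coloneqq\int\Big[(u\otimes u-h\otimes h):\nabla\varphi+(h\otimes u-u\otimes h):\nabla\psi\Big]dx+\sigma\int n\otimes n:\nabla\varphi\,d|\nabla\chi|.
\end{align*}
A classical solution, extended by zero, conserves $E$. If $\divergence\varphi=0$, it also satisfies
\begin{equation*}
\frac d{dt}\int(u\cdot\varphi+h\cdot\psi)dx=\int(u\cdot\partial_t\varphi+h\cdot\partial_t\psi)dx+\flux(U;\varphi,\psi),
\end{equation*}
because $\int_{\parOmega_t}\mc\,\varphi\cdot n\,dS=-\int_{\parOmega_t}n\otimes n:\nabla\varphi\,dS$. Following \cite{EL}, we relax this identity by an amount proportional to the missing energy.

\begin{definition}\label{def_sol}
Let $U_0$ be a state and $0<T\le\infty$. A \emph{dissipative solution} on $[0,T)$ with data $U_0$ consists of states $U(t)$, with $\chi\in L^\infty(0,T;L^1)$ and $u,h\in L^\infty(0,T;L^2)$, and a nonincreasing function $\energy(t)\le E(U_0)$, such that the following hold.
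\begin{enumerate}[label={\rm(\arabic*)},topsep=3pt,itemsep=0pt]
\item The \emph{defect} $\defect(t)\coloneqq\energy(t)-E(U(t))$ is nonnegative for a.e.\ $t$.
\item $\partial_t\chi+\divergence(\chi u)=0$ and $\chi|_{t=0}=\chi_0$ in the sense of distributions.
\item For all $\varphi,\psi\in C_c^\infty([0,T)\times\R^3;\R^3)$ with $\divergence\varphi=0$,
\begin{equation}\label{eq_weak}
\left|\int(u_0\cdot\varphi(0)+h_0\cdot\psi(0))dx+\int_0^T\!\Big[\int(u\cdot\partial_t\varphi+h\cdot\partial_t\psi)dx+\flux(U;\varphi,\psi)\Big]dt\right|\le3\int_0^T\!\lambda\,\defect\,dt,
\end{equation}
where $\lambda(t)\coloneqq\norm{\nabla\varphi(t)}_{L^\infty}+\norm{\nabla\psi(t)}_{L^\infty}$.
\end{enumerate}
\end{definition}

Solutions with $\defect=0$ are distributional solutions with nonincreasing energy. The class also contains varifold solutions (Remark \ref{rem_varifold}), and it allows oscillations and concentrations in $u$ and $h$.

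\step{The comparison functional.}
By a \emph{smooth solution} on $[0,T]$ we mean a $C^\infty$ solution $(v,b,p,\Omega_t)$ of \eqref{eq_MHD}, with velocity $v$ and magnetic field $b$, such that $\Omega_t$ is bounded, $\parOmega_t$ is embedded, and $\R^3\setminus\overline{\Omega_t}$ is connected. The genus of $\parOmega_t$ is arbitrary. Only a fixed finite number of derivatives enters the proofs. We extend $v$ and $b$ to $\R^3$ as in Lemma \ref{lem_ext}.

Let $d(\cdot,t)$ be the signed distance to $\parOmega_t$, negative in $\Omega_t$, and let $\dd\coloneqq\min\{|d|,1\}$. Choose $r_0\in(0,\frac12]$ so small that, for all $t\le T$, normal coordinates are smooth on $\{|d|<3r_0\}$, with Jacobian in $[\frac12,2]$. Set
\begin{equation*}
\xi\coloneqq\gamma(d)\nabla d,
\end{equation*}
where $\gamma$ is smooth, $\gamma(z)=1-z^2$ for $|z|\le r_0$, $0\le\gamma\le1-r_0^2$ for $|z|\ge r_0$, and $\gamma=0$ for $|z|\ge2r_0$. For every unit vector $n$,
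\begin{equation}\label{eq_xi}
2(1-\xi\cdot n)=|n-\xi|^2+1-|\xi|^2\ge|n-\xi|^2+r_0^2\dd^{\,2}.
\end{equation}
We measure the error in the surface and the error in the region by
\begin{equation*}
\tilt\coloneqq\int(1-\xi\cdot n)\,d|\nabla\chi|,\qquad \vol\coloneqq\int|\chi-\chi_{\Omega_t}|\,\dd\,dx,
\end{equation*}
and we define
\begin{equation}\label{eq_rel}
\rel(t)\coloneqq\frac12\int\chi\big(|u-v|^2+|h-b|^2\big)dx+\sigma\tilt(t)+\defect(t),\qquad \Energy(t)\coloneqq\rel(t)+\vol(t).
\end{equation}
The values at $t=0$ are computed from $U_0$, with $\defect(0)=0$.

\begin{theorem}[Weak--strong uniqueness and stability]\label{thm_main1}
Let $\sigma>0$, and let $(v,b,p,\Omega_t)$ be a smooth solution on $[0,T]$. Every dissipative solution on $[0,T)$ with $\int\chi_0\,dx\le V$ satisfies
\begin{equation*}
\Energy(t)+\norm{\chi(t)-\chi_{\Omega_t}}_{L^1}^2\le C\,\Energy(0)\quad\text{for a.e. }t\in(0,T),
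\end{equation*}
where $C$ depends only on $\sigma$, $V$, and the smooth solution. In particular, if the two solutions have the same data, then $U=(\chi_{\Omega_t},\chi_{\Omega_t}v,\chi_{\Omega_t}b)$ and $\defect=0$ for a.e.\ $t\in(0,T)$.
\end{theorem}

There is no hypothesis on the sign of $p$ or of $\partial_np$. The smooth flow may be under tension in its interior and Rayleigh--Taylor unstable at its surface.

\begin{theorem}[Global existence]\label{thm_main2}
Let $\sigma>0$. For every state $U_0$ and every $\delta>0$, there is a dissipative solution on $[0,\infty)$ with data $U_0$ such that $\defect(t)\le\delta$ for a.e.\ $t>0$.
\end{theorem}

\begin{corollary}[Continuation past singularities]\label{cor_cont}
Let $\sigma>0$, and suppose that a solution is smooth on $[0,T]$ for every $T<T_{\max}<\infty$. Then it extends to a dissipative solution on $[0,\infty)$. Every global dissipative solution with the same data agrees with it on $[0,T_{\max})$ and occupies the same region at time $T_{\max}$.
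\end{corollary}

Thus, if a smooth flow runs into a self-intersection, no finite-energy solution can avoid it. We do not claim uniqueness after $T_{\max}$, nor that $\delta=0$ can be reached in Theorem \ref{thm_main2}. Enclosed cavities are excluded from the smooth solution because solenoidal test fields do not determine the pressure inside them.

\step{Viscosity and an ambient fluid.}
Let $0\le\varrho\le1$ and $\nu\ge0$. We surround the plasma by a field-free fluid of density $\varrho$, and put $\rho\coloneqq\chi+\varrho(1-\chi)$. A \emph{$(\varrho,\nu)$-solution} is defined as in Definition \ref{def_sol}, with the following changes.
\begin{itemize}[topsep=3pt,itemsep=0pt]
\item If $\varrho>0$, then $u$ need not vanish outside the plasma, and $\partial_t\rho+\divergence(\rho u)=0$ with the corresponding initial value.
\item In $E$ and $\rel$, the kinetic terms are $\frac12\int\rho|u|^2dx$ and $\frac12\int\rho|u-v|^2dx$.
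\item In \eqref{eq_weak}, the momenta $u,u_0$ become $\rho u,\rho_0u_0$, and $u\otimes u$ becomes $\rho u\otimes u-S$. Here $S$ is any matrix field such that
\begin{equation}\label{eq_diss}
\energy(t)+\frac1\nu\int_0^t\norm{S}_{L^2}^2d\tau\le E(U_0).
\end{equation}
If $\nu=0$, then $S=0$ and the integral is omitted.
\end{itemize}
This covers the Newtonian stress $S=\mu(\nabla u+\nabla u^\top)$ for any viscosity $0\le\mu\le\nu/2$, which may differ between the phases. Classical finite-energy solutions of the viscous non-resistive one-phase and two-phase problems are examples. For $h=0$, so are the varifold solutions of \cite{Abels,FH}.

\begin{theorem}[Singular limits]\label{thm_main3}
Let $(v,b,p,\Omega_t)$ be a smooth solution on $[0,T]$. Consider a $(\varrho,\nu)$-solution on $[0,T)$ with surface tension $\sigma$ and $\int\chi_0\,dx\le V$. Assume one of the following.
\begin{enumerate}[topsep=3pt,itemsep=0pt]
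\item[{\rm(S)}] $\sigma>0$, and the smooth solution has the same surface tension.
\item[{\rm(Z)}] $\sigma\ge0$ is arbitrary, the smooth solution has zero surface tension, and $p\ge c\,|d|$ in $\Omega_t$ for some $c>0$. In this case we take $\xi=0$ in the definition of $\tilt$.
\end{enumerate}
Then
\begin{equation}\label{eq_limit}
\Energy(t)+\norm{\chi(t)-\chi_{\Omega_t}}_{L^1}^2\le C\big(\Energy(0)+\varrho+\nu\big)\quad\text{for a.e. }t\in(0,T).
\end{equation}
The constant $C$ is independent of $\varrho$ and $\nu$, and in case {\rm(Z)} also of $\sigma$.
\end{theorem}

Suppose that the data agree in $\Omega_0$ and that $u_0$ is bounded in $L^2(\R^3)$. Then the $L^2$ error of $(u,h)$ in the plasma and the $L^1$ error of $\chi$ are $O(\sqrt{\varrho+\nu})$ in case (S), and $O(\sqrt{\sigma+\varrho+\nu})$ in case (Z). By Hopf's lemma, the pressure condition in (Z) holds for every irrotational drop with $b=0$ and nonconstant velocity.

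With $\sigma=\varrho=\nu=0$, case (Z) is a weak--strong uniqueness theorem without surface tension. Its pressure condition cannot be dropped, so Theorem \ref{thm_main1} is a genuinely capillary effect.

\begin{proposition}\label{pro_spray}
Let $\sigma=0$, let $\Omega_0$ be the unit ball, and let $u_0=e_3\times x$ and $h_0=0$ in $\Omega_0$. These data have a global smooth solution. They also have a distributional solution with constant energy which differs from the smooth one for every $t>0$.
\end{proposition}

\subsection{Strategy of the proof}
We describe the proof of Theorem \ref{thm_main1}. Write $g=\chi-\chi_{\Omega_t}$.

\step{Step 1. Integration by parts in time.}
All terms in the evolution of $\rel$ are quadratic in the error, except
\begin{equation*}
\int\chi\,(u-v)\cdot\nabla f\,dx,\qquad f=p-\sigma\divergence\xi.
\end{equation*}
This term cannot be estimated directly from an $L^2$ bound on $u-v$. However, $f$ vanishes on $\parOmega_t$. By the transport equation for $\chi$, the term equals $\frac d{dt}\int gf\,dx$ up to $O(\vol)$. The quantity $-\int gf\,dx$ is the analogue of the Taylor term in the distance functional of \cite{IPTT1}. It has size $\vol$ and, in general, no sign.

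\step{Step 2. Interpolation.}
We show that for every set of finite perimeter and every $\varepsilon>0$,
\begin{equation*}
\vol\le\varepsilon\,\tilt+C_\varepsilon\norm{g}_*^2,
\end{equation*}
where $\norm{\cdot}_*$ is the norm dual to bounded Lipschitz functions. For small graphs this is Ehrling's inequality between $H^1$, $L^2$, and a weak norm. The point is that it survives folds, droplets, and cavities. Related comparisons between sets and graphs occur in \cite{AFM,FH}.

\step{Step 3. Transport of the weak norm.}
Unlike $\vol$, the norm $\norm{g}_*$ is controlled by the time integral of $\norm{\chi(u-v)}_{L^2}$. Gr\"onwall's inequality then closes the argument.

\step{Structure of the paper.}
Section \ref{sec2} derives the relative energy inequality. Section \ref{sec3} proves the interpolation inequality and Theorems \ref{thm_main1} and \ref{thm_main3}. Section \ref{sec4} constructs global solutions, and Section \ref{sec5} proves Proposition \ref{pro_spray}. We use standard facts about $BV$ functions from \cite{AFP}.

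\section{Time evolution of the relative energy}\label{sec2}
Theorem \ref{thm_main1} is case (S) of Theorem \ref{thm_main3} with $\varrho=\nu=0$. We therefore work with a $(\varrho,\nu)$-solution in either case (S) or case (Z). Constants $C$ have the dependence allowed in Theorem \ref{thm_main3}. We write
\begin{equation*}
\DV\coloneqq\partial_t+v\cdot\nabla,\qquad w\coloneqq u-v,\qquad k\coloneqq h-b,\qquad g\coloneqq\chi-\chi_{\Omega_t}.
\end{equation*}

\begin{lemma}\label{lem_ext}
The fields $v,b$ have smooth compactly supported extensions to $[0,T]\times\R^3$ with $\divergence v=0$. The pressure has a smooth extension which is constant outside a compact set. These extensions can be chosen so that the following hold.
\begin{enumerate}[label={\rm(\arabic*)},topsep=3pt,itemsep=0pt]
\item The function $f\coloneqq p-\sigma\divergence\xi$ satisfies $|f|+|\DV f|\le C\dd$.
\item In case {\rm(Z)}, there is $c'>0$ such that $f\ge c'\dd$ in $\Omega_t$ and $f\le-c'\dd$ outside $\Omega_t$.
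\item With $M=\nabla v$, every unit vector $n$ satisfies
\begin{equation}\label{eq_calib}
\big|\,n\cdot Mn+(\DV\xi-M\xi)\cdot n\,\big|\le C(1-\xi\cdot n).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $b$ and $p$ smoothly with compact support. Let $\Phi_t$ be the flow of any smooth compactly supported extension of $v$, so that $\Phi_t(\Omega_0)=\Omega_t$. The two-form $\Phi_t^*(\iota_v\,dx)$ is closed on $\overline{\Omega_0}$. Since the complement of $\overline{\Omega_0}$ is connected, Alexander duality gives $H^2(\overline{\Omega_0};\R)=0$. By Hodge theory the form has a primitive which is smooth in $(x,t)$. Extend this primitive with compact support, push it forward by $\Phi_t$, and take its exterior derivative. This gives the solenoidal extension of $v$.

In case (Z) we have $\partial_np\le-c$ on $\parOmega_t$. Hence $p\le-cd/2$ in a thin outer collar. Interpolating inside this collar between $p$ and the constant $-1$ gives (2).

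In case (S), $\divergence\xi=\mc$ on $\parOmega_t$, because $\gamma(0)=1$ and $\gamma'(0)=0$. So in both cases $f=0$ on $\parOmega_t$. Since $\DV$ is tangent to the moving boundary, $\DV f=0$ there as well. This proves (1).

Statement (3) is trivial in case (Z). In case (S) we argue as in \cite{FH}. Set
\begin{equation*}
L\coloneqq\DV\xi+M^\top\xi-(\xi\cdot M\xi)\xi.
\end{equation*}
On $\parOmega_t$ we have $\DV d=0$, so $\nabla\DV d=\DV\nabla d+M^\top\nabla d$ is parallel to $\nabla d$ there. Its normal component is $\nabla d\cdot M\nabla d$, because $|\nabla d|=1$. Thus $L=0$ on $\parOmega_t$, and $|L|\le C\dd$. Moreover,
\begin{equation*}
L\cdot\xi=\gamma(d)\gamma'(d)\,\DV d+(1-|\xi|^2)\,\xi\cdot M\xi=O(\dd^{\,2}).
\end{equation*}
The expression in \eqref{eq_calib} equals
\begin{equation*}
(n-\xi)\cdot M(n-\xi)-(1-\xi\cdot n)\,\xi\cdot M\xi+L\cdot(n-\xi)+L\cdot\xi,
\end{equation*}
and \eqref{eq_xi} bounds each term.
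\end{proof}

Call $t$ a \emph{good time} if it is a Lebesgue point of $(\chi,\rho u,h)$ in $L^1\times L^2\times L^2$, $U(t)$ is a state, and $\defect(t)\ge0$. Almost every time is good. Inserting a cutoff in time into the weak formulation gives, at every good time,
\begin{equation}\label{eq_endpoint}
\left|\Big[\int(\rho u\cdot\varphi+h\cdot\psi)dx\Big]_0^t-\int_0^t\Big[\int(\rho u\cdot\partial_t\varphi+h\cdot\partial_t\psi)dx+\flux(U;\varphi,\psi)\Big]d\tau\right|\le3\int_0^t\lambda\,\defect\,d\tau.
\end{equation}
Here $\flux$ contains $\rho u\otimes u-S$. In the same way,
\begin{equation}\label{eq_transport}
\Big[\int\chi\zeta\,dx\Big]_0^t=\int_0^t\!\!\int\chi\big(\DV\zeta+w\cdot\nabla\zeta\big)dx\,d\tau.
\end{equation}
Since $\chi$ and $\chi u$ are integrable, \eqref{eq_transport} holds for every smooth $\zeta$ which is bounded together with its first derivatives. In particular, $\int\chi\,dx$ is conserved. The smooth solution satisfies $\frac d{dt}\int_{\Omega_t}\zeta\,dx=\int_{\Omega_t}\DV\zeta\,dx$. Subtracting,
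\begin{equation}\label{eq_transportg}
\Big[\int g\zeta\,dx\Big]_0^t=\int_0^t\!\!\int\big(g\,\DV\zeta+\chi\,w\cdot\nabla\zeta\big)dx\,d\tau.
\end{equation}

\begin{proposition}\label{pro_rel}
At every good time $t$,
\begin{equation}\label{eq_relineq}
\Big[\rel-\int gf\,dx\Big]_0^t\le C\int_0^t\Energy\,d\tau+C(\varrho+\nu).
\end{equation}
\end{proposition}
\begin{proof}
\step{Step 1. Expansion of $\rel$.}
Since $\int\xi\cdot n\,d|\nabla\chi|=\int\chi\divergence\xi\,dx$ and $h=\chi h$, we have
\begin{equation*}
\rel=\energy-\int(\rho u\cdot v+h\cdot b)dx+\frac12\int\big(\rho|v|^2+\chi|b|^2\big)dx-\sigma\int\chi\divergence\xi\,dx.
\end{equation*}
For the first term we use \eqref{eq_diss}, and for the second \eqref{eq_endpoint} with $(\varphi,\psi)=(v,b)$. For the remaining terms we use the transport equations for $\rho$ and $\chi$. This gives
\begin{equation}\label{eq_expand}
\rel(t)-\rel(0)\le\int_0^t\big(I_1+I_2+I_3+C\defect\big)d\tau,
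\end{equation}
where
\begin{align*}
I_1&\coloneqq-\int\rho\,w\cdot(\partial_tv+u\cdot\nabla v)dx-\int\chi\,k\cdot(\partial_tb+u\cdot\nabla b)dx+\int\big[h\cdot(h\cdot\nabla v)+u\cdot(h\cdot\nabla b)\big]dx,\\
I_2&\coloneqq-\sigma\int n\cdot Mn\,d|\nabla\chi|-\sigma\int\chi\,\DV(\divergence\xi)\,dx-\sigma\int\chi\,w\cdot\nabla(\divergence\xi)\,dx,\\
I_3&\coloneqq\int S:\nabla v\,dx-\frac1\nu\norm{S}_{L^2}^2.
\end{align*}
By Young's inequality, $I_3\le C\nu$. If $\nu=0$, then $I_3$ is absent.

\step{Step 2. Estimate of $I_1$.}
Since $\divergence h=0$ in $\R^3$, we have $\int h\cdot\nabla(v\cdot b)\,dx=0$. The last integral in $I_1$ therefore equals
\begin{equation*}
\int\chi\big[k\cdot(h\cdot\nabla v)+w\cdot(h\cdot\nabla b)\big]dx.
\end{equation*}
Introduce the residuals
\begin{equation*}
r_1\coloneqq\DV v-b\cdot\nabla b+\nabla p,\qquad r_2\coloneqq\DV b-b\cdot\nabla v.
\end{equation*}
Substituting $u=v+w$ and $h=b+k$, we find
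\begin{align*}
I_1={}&\int\chi\,w\cdot\nabla p\,dx-\int\chi\,(w\cdot r_1+k\cdot r_2)\,dx-\varrho\int(1-\chi)\,w\cdot\DV v\,dx\\
&-\int\rho\,w\cdot(w\cdot\nabla v)\,dx+\int\chi\big[k\cdot(k\cdot\nabla v)+w\cdot(k\cdot\nabla b)-k\cdot(w\cdot\nabla b)\big]dx.
\end{align*}
The second line is at most $C\rel$. The third integral in the first line is at most $C(\rel+\varrho)$. The residuals are smooth, compactly supported, and zero in $\Omega_t$, so
\begin{equation*}
\int\chi\big(|r_1|^2+|r_2|^2\big)dx\le C\int\chi(1-\chi_{\Omega_t})\,\dd^{\,2}dx\le C\vol.
\end{equation*}
Hence $I_1\le\int\chi\,w\cdot\nabla p\,dx+C(\Energy+\varrho)$.

\step{Step 3. Estimate of $I_2$.}
Since $\divergence v=0$, we have $\DV(\divergence\xi)=\divergence(\DV\xi-M\xi)$. By the Gauss--Green formula, the first two terms of $I_2$ add up to
\begin{equation*}
-\sigma\int\big[n\cdot Mn+(\DV\xi-M\xi)\cdot n\big]d|\nabla\chi|.
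\end{equation*}
By \eqref{eq_calib}, this is at most $C\sigma\tilt\le C\rel$.

\step{Step 4. The linear term.}
So far we have shown that
\begin{equation*}
\rel(t)-\rel(0)\le\int_0^t\!\!\int\chi\,w\cdot\nabla f\,dx\,d\tau+C\int_0^t\Energy\,d\tau+C(\varrho+\nu).
\end{equation*}
By \eqref{eq_transportg} with $\zeta=f$, the double integral equals $\big[\int gf\,dx\big]_0^t-\int_0^t\!\int g\,\DV f\,dx\,d\tau$. By Lemma \ref{lem_ext}(1), $|\int g\,\DV f\,dx|\le C\vol$. This proves \eqref{eq_relineq}.
\end{proof}

\section{Weak--strong uniqueness and singular limits}\label{sec3}
\subsection{An interpolation inequality for sets of finite perimeter}
For $g\in L^1(\R^3)$, define
\begin{equation*}
\norm{g}_*\coloneqq\sup\Big\{\int g\zeta\,dx:\ \zeta\in C^\infty(\R^3),\ |\zeta|\le1,\ |\nabla\zeta|\le1\Big\}\le\norm{g}_{L^1}.
\end{equation*}
Suppose that $g\in BV$ takes values in $\{0,\pm1\}$. Let $g_r$ be its mollification at scale $r\in(0,1]$. Then $|g|=g(g-g_r)+gg_r$, with $|g_r|\le1$ and $|\nabla g_r|\le C/r$. Hence
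\begin{equation}\label{eq_linear}
\norm{g}_{L^1}\le Cr\,|\nabla g|(\R^3)+\frac Cr\norm{g}_*.
\end{equation}
This inequality involves the full perimeter, which is not small. We need a version in which only the excess $\tilt$ appears.

\begin{proposition}\label{pro_interp}
Let $\xi=\gamma(d)\nabla d$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $t\in[0,T]$ and all $\chi\in BV(\R^3;\{0,1\})$,
\begin{equation}\label{eq_interp}
\vol\le\varepsilon\,\tilt+C_\varepsilon\norm{\chi-\chi_{\Omega_t}}_*^2.
\end{equation}
\end{proposition}
\begin{proof}
Write $\Gamma=\parOmega_t$, $g=\chi-\chi_{\Omega_t}$, and $N=\norm{g}_*$. All constants are uniform in $t$, since the surfaces form a compact smooth family. We use two small parameters $\ell\le r_0$ and $\kappa\le1$, to be chosen in this order depending on $\varepsilon$. Constants $C$ are independent of both, while $C_\ell$ may depend on $\ell$.

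\step{Step 1. Large deviations.}
We have $|\nabla\chi|(\R^3)=\tilt+\int\chi\divergence\xi\,dx\le\tilt+C$. So \eqref{eq_linear} gives
\begin{equation}\label{eq_L1}
\vol\le\norm{g}_{L^1}\le Cr(1+\tilt)+CN/r,\qquad 0<r\le1.
\end{equation}
Suppose that $\tilt+N^2\ge\kappa$. Using $N/r\le r+N^2/r^3$ and $1\le(\tilt+N^2)/\kappa$, we obtain
\begin{equation*}
\vol\le\frac{Cr}\kappa(\tilt+N^2)+\frac C{r^3}N^2.
\end{equation*}
Taking $r$ to be a small multiple of $\varepsilon\kappa$ proves \eqref{eq_interp} in this case. From now on we assume that $\tilt+N^2<\kappa$. Then \eqref{eq_L1} with $r=\kappa^{1/4}$ gives
\begin{equation}\label{eq_small}
\norm{g}_{L^1}\le C\kappa^{1/4}.
\end{equation}

\step{Step 2. Droplets and cavities away from $\Gamma$.}
Since $\dd$ vanishes on $\Gamma$, the product rule and \eqref{eq_xi} give
\begin{equation*}
\big|\nabla(g\dd^{\,2})\big|(\R^3)\le\int\dd^{\,2}\,d|\nabla\chi|+2\int|g|\,\dd\,dx\le C(\tilt+\vol).
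\end{equation*}
By H\"older's inequality, the embedding $BV(\R^3)\subset L^{3/2}(\R^3)$, and \eqref{eq_small},
\begin{equation*}
\int|g|\,\dd^{\,2}dx\le\norm{g}_{L^1}^{1/3}\norm{g\dd^{\,2}}_{L^{3/2}}\le C\kappa^{1/12}(\tilt+\vol).
\end{equation*}
Therefore
\begin{equation}\label{eq_far}
Z\coloneqq\int_{\{|d|>\ell/2\}}|g|\,dx\le C_\ell\,\kappa^{1/12}(\tilt+\vol).
\end{equation}

\step{Step 3. Reduction to a height function.}
On $\{|d|<\ell\}$ use the coordinates $x=y+z\nabla d(y)$, with $y\in\Gamma$ and $|z|<\ell$. Then $dx=J\,dS(y)\,dz$ with $\frac12\le J\le2$. Let $\tilde\chi(y,z)=\chi(x)$. This is a $BV$ function on $\Gamma\times(-\ell,\ell)$. The coordinate direction $\partial_z$ is $\nabla d$, and the directions along $\Gamma$ are orthogonal to $\nabla d$. Identifying measures through the coordinate map, we get
\begin{equation}\label{eq_measures}
\partial_z\tilde\chi=-J^{-1}(n\cdot\nabla d)\,|\nabla\chi|,\qquad |\nabla_y\tilde\chi|\le C\,|n-\nabla d|\,|\nabla\chi|.
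\end{equation}
Also, by \eqref{eq_xi} and $|\xi-\nabla d|=d^2$,
\begin{equation}\label{eq_tiltd}
2(1-n\cdot\nabla d)=|n-\nabla d|^2\le C(1-\xi\cdot n)\quad\text{on }\{|d|<\ell\}.
\end{equation}
Define the averaged height
\begin{equation*}
s(y)\coloneqq\int_{-\ell}^\ell\big(\tilde\chi(y,z)-\mathbf 1_{z<0}\big)dz.
\end{equation*}
For each $y$ we have the identity
\begin{equation}\label{eq_rearrange}
\int_{-\ell}^\ell z\big(\tilde\chi-\mathbf 1_{z<0}\big)dz=\frac{s(y)^2}2+\iint_{-\ell<z<z'<\ell}\big(1-\tilde\chi(y,z)\big)\tilde\chi(y,z')\,dz\,dz'.
\end{equation}
Indeed, with $m=\int\tilde\chi\,dz=s+\ell$, the double integral equals $\int z\tilde\chi\,dz+\ell m-m^2/2$, which is $\int z\tilde\chi\,dz+(\ell^2-s^2)/2$.

The integrand on the left of \eqref{eq_rearrange} is $|g||d|$. The integrand of the double integral is the positive part of $\tilde\chi(y,z')-\tilde\chi(y,z)$. For a.e.\ $z<z'$, its integral over $\Gamma$ is at most the total mass of $(\partial_z\tilde\chi)^+$. By \eqref{eq_measures}, that measure is carried by $\{n\cdot\nabla d<0\}$, where $1-\xi\cdot n\ge1$. So its mass is at most $2\tilt$. Integrating \eqref{eq_rearrange} over $\Gamma$ yields
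\begin{equation}\label{eq_near}
\vol\le Z+\int_\Gamma s^2\,dS+C\ell^2\,\tilt.
\end{equation}

\step{Step 4. Oscillation of the height function.}
Let $Q\subset\Gamma$ be open, and let $Q^\ell$ be the part of $\{|d|<\ell\}$ above $Q$. Set
\begin{equation*}
\tilt(Q)\coloneqq\int_{Q^\ell}(1-\xi\cdot n)\,d|\nabla\chi|.
\end{equation*}
Since $0\le\tilde\chi\le1$, we have $-\partial_z\tilde\chi(Q^\ell)\le|Q|$. By \eqref{eq_measures} and \eqref{eq_tiltd},
\begin{equation*}
\frac12|\nabla\chi|(Q^\ell)\le\int_{Q^\ell}J^{-1}(1-n\cdot\nabla d)\,d|\nabla\chi|-\partial_z\tilde\chi(Q^\ell)\le C\,\tilt(Q)+|Q|.
\end{equation*}
Next, $s\in BV(\Gamma)$ with $|\nabla s|(Q)\le|\nabla_y\tilde\chi|(Q^\ell)$. The Cauchy--Schwarz inequality, \eqref{eq_measures}, and \eqref{eq_tiltd} now give
\begin{equation}\label{eq_grads}
\big(|\nabla s|(Q)\big)^2\le C\,|\nabla\chi|(Q^\ell)\,\tilt(Q)\le C\big(|Q|+\kappa\big)\tilt(Q).
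\end{equation}

Take $\ell$ small compared with the injectivity radius of $\Gamma$. Cover $\Gamma$ by geodesic discs $Q_i$ of radius $\ell$, with overlap bounded independently of $\ell$. Choose $\zeta_i\in C_c^\infty(Q_i)$ with
\begin{equation*}
\int_\Gamma\zeta_i\,dS=1,\qquad 0\le\zeta_i\le C\ell^{-2},\qquad |\nabla\zeta_i|\le C\ell^{-3},
\end{equation*}
and put $s_i\coloneqq\int_\Gamma s\zeta_i\,dS$. In two dimensions the Sobolev--Poincar\'e inequality
\begin{equation*}
\norm{s-s_i}_{L^2(Q_i)}\le C\,|\nabla s|(Q_i)
\end{equation*}
is scale invariant, so its constant does not depend on $\ell$. Together with \eqref{eq_grads}, it gives
\begin{equation}\label{eq_osc}
\sum_i\norm{s-s_i}_{L^2(Q_i)}^2\le C(\ell^2+\kappa)\,\tilt.
\end{equation}

\step{Step 5. Local averages and conclusion.}
We have $s_i=\int_{\{|d|<\ell\}}g\,\zeta_i(y)J^{-1}dx$. Replace the indicator of $\{|d|<\ell\}$ by $\omega(d/\ell)$, where $\omega\in C_c^\infty((-1,1);[0,1])$ equals one on $[-\frac12,\frac12]$. This changes the integral by at most $C_\ell Z$ and makes the test function smooth. Hence $|s_i|\le C_\ell(N+Z)$. By \eqref{eq_small}, $Z^2\le CZ$. Combining this with \eqref{eq_far}, \eqref{eq_near}, and \eqref{eq_osc}, we arrive at
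\begin{equation*}
\vol\le C(\ell^2+\kappa)\,\tilt+C_\ell\,\kappa^{1/12}(\tilt+\vol)+C_\ell N^2.
\end{equation*}
Choose $\ell$ with $C\ell^2\le\varepsilon/4$. Then choose $\kappa$ with $C\kappa+C_\ell\kappa^{1/12}\le\min\{\varepsilon/4,1/2\}$. Since $\vol$ is finite, it can be absorbed on the left, and \eqref{eq_interp} follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm_main1} and \ref{thm_main3}}
We first note that
\begin{equation}\label{eq_L1V}
\norm{g}_*^2\le\norm{g}_{L^1}^2\le C\,\vol.
\end{equation}
Indeed, $\norm{g}_{L^1}\le Cr+\vol/r$ for $0<r\le1$. If $\vol\le1$, we optimize in $r$. Otherwise we use $\norm{g}_{L^1}\le V+|\Omega_0|$.

\begin{lemma}\label{lem_weaknorm}
At every good time $t$,
\begin{equation*}
\norm{g(t)}_*^2\le C\,\vol(0)+C\int_0^t\rel\,d\tau.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\zeta_*$ be admissible in the definition of $\norm{\cdot}_*$. Solve $\DV\zeta=0$ on $[0,t]$ with $\zeta(t)=\zeta_*$. Then $|\zeta|\le1$ and $|\nabla\zeta|\le C$. By \eqref{eq_transportg},
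\begin{equation*}
\int g(t)\zeta_*\,dx\le C\norm{g(0)}_*+C\int_0^t\norm{\chi w}_{L^1}d\tau\le C\norm{g(0)}_*+C\int_0^t(2V\rel)^{1/2}d\tau.
\end{equation*}
Take the supremum over $\zeta_*$, square, and use \eqref{eq_L1V}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main3}]
In case (Z), $g\le0$ in $\Omega_t$ and $g\ge0$ outside. So Lemma \ref{lem_ext} gives
\begin{equation*}
c'\,\vol\le-\int gf\,dx\le C\,\vol.
\end{equation*}
Proposition \ref{pro_rel} then yields, at every good time,
\begin{equation}\label{eq_gronwall}
\Energy(t)\le C\big(\Energy(0)+\varrho+\nu\big)+C\int_0^t\Energy\,d\tau.
\end{equation}
No constant depends on $\sigma$, since $f=p$ in this case.

In case (S) we only know that $|\int gf\,dx|\le C_1\vol$ for some constant $C_1$. Proposition \ref{pro_rel} gives
\begin{equation*}
\rel(t)+\vol(t)\le(C_1+1)\vol(t)+C\big(\Energy(0)+\varrho+\nu\big)+C\int_0^t\Energy\,d\tau.
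\end{equation*}
Apply Proposition \ref{pro_interp} with $\varepsilon=\sigma/(2C_1+2)$, and then Lemma \ref{lem_weaknorm}. Since $\sigma\tilt\le\rel$,
\begin{equation*}
(C_1+1)\vol(t)\le\frac12\rel(t)+C\,\vol(0)+C\int_0^t\rel\,d\tau.
\end{equation*}
Thus \eqref{eq_gronwall} holds in this case too.

The function $\Energy$ is essentially bounded. Gr\"onwall's inequality and \eqref{eq_L1V} give \eqref{eq_limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main1}]
The estimate is case (S) with $\varrho=\nu=0$. If the data agree, then $\Energy(0)=0$, because $\xi=n$ on $\parOmega_0$. Hence $\Energy(t)=0$ for a.e.\ $t$. The vanishing of $\vol$ gives $\chi=\chi_{\Omega_t}$. The vanishing of $\rel$ then identifies $u$ and $h$, and gives $\defect=0$.
\end{proof}

\section{Existence of global solutions}\label{sec4}
\subsection{Convexity of the fluxes}
The constant $3$ in \eqref{eq_weak} comes from the following lemma.

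\begin{lemma}\label{lem_convex}
Let $M,K$ be matrices with $|M|+|K|\le\lambda$. The functions
\begin{gather*}
(u,h)\longmapsto\frac{3\lambda}2\big(|u|^2+|h|^2\big)+(u\otimes u-h\otimes h):M+(h\otimes u-u\otimes h):K,\\
q\longmapsto3\lambda|q|+\frac{q\cdot Mq}{|q|}
\end{gather*}
are nonnegative and convex on $\R^6$ and $\R^3$, respectively.
\end{lemma}
\begin{proof}
The first function is a quadratic form whose last two terms are bounded by $\lambda(|u|^2+|h|^2)$. So it is nonnegative, and hence convex.

The second function is nonnegative and homogeneous of degree one. It suffices to check its convexity on each plane through the origin. In suitable polar coordinates it equals $rG(\theta)$, where $G=3\lambda+\alpha+\beta\cos2\theta$ and $|\alpha|+|\beta|\le|M|$. Convexity is equivalent to $G+G''\ge0$, and $G+G''=3\lambda+\alpha-3\beta\cos2\theta\ge0$.
\end{proof}

\begin{remark}\label{rem_varifold}
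In a varifold solution, the surface terms are computed from a measure $W$ on $\R^3\times\mathbb S^2$ whose first moment in the second variable is $-\nabla\chi$. Jensen's inequality and Lemma \ref{lem_convex}, applied to $\pm\nabla\varphi$, give
\begin{equation*}
\left|\int q\otimes q:\nabla\varphi\,dW-\int n\otimes n:\nabla\varphi\,d|\nabla\chi|\right|\le3\norm{\nabla\varphi}_{L^\infty}\Big(\int dW-\int d|\nabla\chi|\Big).
\end{equation*}
So varifold solutions obeying the energy inequality satisfy \eqref{eq_weak}, and the excess area is part of the defect.
\end{remark}

\subsection{Proof of Theorem \ref{thm_main2}}
\step{Step 1. Approximate solutions.}
Let $\varphi_1,\varphi_2,\dots$ be linearly independent solenoidal fields in $C_c^\infty(\R^3)$ whose span is dense, in the $C^1$ norm, among all such fields. Fix $j$ and put $\varrho_j=1/j$. We look for a velocity
\begin{equation*}
\tilde u=\sum_{i\le j}c_i(t)\varphi_i
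\end{equation*}
with flow $X$. The region and the magnetic field are transported exactly:
\begin{equation*}
\chi_j\circ X=\chi_0,\qquad h_j\circ X=(\nabla X)h_0,\qquad \rho_j\coloneqq\chi_j+\varrho_j(1-\chi_j).
\end{equation*}
The momenta $P_i=\int\rho_j\tilde u\cdot\varphi_i\,dx$, $i\le j$, are required to satisfy
\begin{equation}\label{eq_galerkin}
\dot P_i=\int(\rho_j\tilde u\otimes\tilde u-h_j\otimes h_j):\nabla\varphi_i\,dx+\sigma\int n\otimes n:\nabla\varphi_i\,d|\nabla\chi_j|,\qquad P_i(0)=\int u_0\cdot\varphi_i\,dx.
\end{equation}

Write $\rho_j=\varrho_j+(1-\varrho_j)\chi_j$, and pull back by $X$ every integral which contains $\chi_j$ or $h_j$. With $q=(\nabla X)^{-\top}n_0$, the surface integral becomes
\begin{equation*}
\int\frac{q\otimes q}{|q|}:\big((\nabla\varphi_i)\circ X\big)\,d|\nabla\chi_0|.
\end{equation*}
The matrix relating $c$ to $P$ is bounded below by $\varrho_j$ times the Gram matrix of $\varphi_1,\dots,\varphi_j$. Therefore \eqref{eq_galerkin} and $\dot X=\tilde u\circ X$ form an ordinary differential equation for $(X-\mathrm{id},P)\in C_b^1(\R^3;\R^3)\times\R^j$. Its right-hand side is locally Lipschitz wherever $\inf\det\nabla X>0$. It has a local solution, and $\det\nabla X=1$ because $\tilde u$ is solenoidal.

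The transport formulas give
\begin{equation*}
\frac d{dt}\frac12\int|h_j|^2dx=\int h_j\otimes h_j:\nabla\tilde u\,dx,\qquad \frac d{dt}\int d|\nabla\chi_j|=-\int n\otimes n:\nabla\tilde u\,d|\nabla\chi_j|.
\end{equation*}
Multiply \eqref{eq_galerkin} by $c_i$, sum over $i$, and use $\partial_t\rho_j+\divergence(\rho_j\tilde u)=0$. It follows that
\begin{equation*}
\frac12\int\big(\rho_j|\tilde u|^2+|h_j|^2\big)dx+\sigma\int d|\nabla\chi_j|
\end{equation*}
is conserved. At $t=0$ we have $\int\rho_j|\tilde u|^2dx=\int u_0\cdot\tilde u\,dx$. As $u_0=\chi_0u_0$, this is at most $\norm{u_0}_{L^2}^2$ by the Cauchy--Schwarz inequality. So the $c_i$ stay bounded, and the solution is global.

Set $u_j=\chi_j\tilde u$. The field $h_j$ is solenoidal and vanishes on $\{\chi_j=0\}$, so $U_j=(\chi_j,u_j,h_j)$ is a state. We have shown that
\begin{equation}\label{eq_energyj}
E(U_j)+e_j\le E(U_0),\qquad e_j\coloneqq\frac{\varrho_j}2\int(1-\chi_j)|\tilde u|^2dx.
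\end{equation}
The equation for $\chi_j$ holds exactly. So does the induction equation: differentiating $\int(\nabla X)h_0\cdot(\psi\circ X)\,dx$ and using $\divergence h_j=0$ gives
\begin{equation*}
\frac d{dt}\int h_j\cdot\psi\,dx=\int\big[h_j\cdot\partial_t\psi+(h_j\otimes u_j-u_j\otimes h_j):\nabla\psi\big]dx.
\end{equation*}

\step{Step 2. Compactness.}
By \eqref{eq_energyj} and conservation of volume, $\chi_j$ is bounded in $L^\infty_tBV$ and $u_j$ is bounded in $L^\infty_t(L^1\cap L^2)$. Hence $\norm{\chi_j(t)-\chi_j(t')}_*\le C|t-t'|$, and \eqref{eq_linear} gives
\begin{equation}\label{eq_holder}
\norm{\chi_j(t)-\chi_j(t')}_{L^1}\le C|t-t'|^{1/2}\quad\text{for }|t-t'|\le1.
\end{equation}
Testing the transport equation with a cutoff at radius $R$ gives
\begin{equation*}
\int_{\{|x|>2R\}}\chi_j(t)\,dx\le\int_{\{|x|>R\}}\chi_0\,dx+\frac{Ct}R.
\end{equation*}
By compactness in $BV$ and the Arzel\`a--Ascoli theorem, a subsequence satisfies
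\begin{equation*}
\chi_j\to\chi\ \text{in }C_{\mathrm{loc}}([0,\infty);L^1),\qquad (u_j,h_j)\overset{*}{\rightharpoonup}(u,h)\ \text{in }L^\infty(0,\infty;L^2).
\end{equation*}
The strong convergence of $\chi_j$ shows that $\chi\in\{0,1\}$ and that $u=h=0$ on $\{\chi=0\}$. The linear relations $\divergence h_j=0$ and $\partial_t\chi_j+\divergence u_j=0$ pass to the limit. By lower semicontinuity, $U=(\chi,u,h)$ is a state with $E(U(t))\le E(U_0)$ for a.e.\ $t$. We set $\energy\equiv E(U_0)$.

\step{Step 3. Passage to the limit.}
Let $\varphi$ be a finite sum of terms $\theta_i(t)\varphi_i(x)$ with $\theta_i\in C_c^\infty([0,\infty))$, and let $\psi$ be any test field. Denote by $\Lambda(U)$ the expression inside the absolute value in \eqref{eq_weak}. For large $j$, Step 1 gives
\begin{equation*}
\Lambda(U_j)=-\varrho_j\int_0^\infty\!\!\int(1-\chi_j)\big(\tilde u\cdot\partial_t\varphi+\tilde u\otimes\tilde u:\nabla\varphi\big)dx\,dt\le C\sqrt{\varrho_j}+2\int_0^\infty\lambda\,e_j\,dt.
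\end{equation*}
By \eqref{eq_energyj},
\begin{equation}\label{eq_lsc}
\Lambda(U_j)+3\int_0^\infty\lambda\,E(U_j)\,dt\le3E(U_0)\int_0^\infty\lambda\,dt+C\sqrt{\varrho_j}.
\end{equation}
The left side consists of a constant, a linear term in $(u_j,h_j)$, and the integrals of the two functions in Lemma \ref{lem_convex}. The quadratic integral is weakly lower semicontinuous in $L^2$. For the surface integral we use Reshetnyak's theorem \cite[Theorem 2.38]{AFP}. It states that the integral of a continuous nonnegative function, convex and homogeneous of degree one in the direction of a vector measure, is lower semicontinuous under weak-$*$ convergence of the measure. We apply it at each time and then use Fatou's lemma.

Letting $j\to\infty$ in \eqref{eq_lsc} gives $\Lambda(U)\le3\int_0^\infty\lambda\defect\,dt$. Changing the sign of $(\varphi,\psi)$ gives \eqref{eq_weak}. Both sides of \eqref{eq_weak} are continuous in $\varphi$ for the $C^1_tC^1_x$ norm on a bounded time interval. By density, \eqref{eq_weak} holds for all solenoidal test fields. Thus every state $U_0$ has a global dissipative solution with $\energy\equiv E(U_0)$.

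\step{Step 4. Making the defect small.}
We discard the defect whenever it becomes large. Such restarts are familiar from the selection of semiflows \cite{BFH}. Take the solution of Step 3. If $\defect\le\delta$ a.e., there is nothing to do. Otherwise let $\tau$ be the essential infimum of $\{t:\defect(t)>\delta\}$, and choose good times $t_m\to\tau$ with $\defect(t_m)>\delta$. Along a subsequence, $\chi(t_m)\to\chi(\tau)$ in $L^1$ and $(u,h)(t_m)\rightharpoonup(u_*,h_*)$ in $L^2$. Then $U_*=(\chi(\tau),u_*,h_*)$ is a state, and
\begin{equation*}
E(U_*)\le E(U_0)-\delta.
\end{equation*}
Passing to the limit in \eqref{eq_endpoint} shows that this inequality holds on $[0,\tau]$ with final value $U_*$.

Apply Step 3 to $U_*$, and use the resulting solution for $t>\tau$, with $\energy=E(U_*)$. Adding the inequalities on $[0,\tau]$ and $[\tau,\infty)$ shows that the glued function is a dissipative solution with data $U_0$. Its defect is at most $\delta$ on $(0,\tau)$. We repeat the procedure on the new piece. Each restart lowers the nonnegative function $\energy$ by at least $\delta$, so the process ends after at most $E(U_0)/\delta$ steps. \qed

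\begin{proof}[Proof of Corollary \ref{cor_cont}]
Theorem \ref{thm_main2} gives a global dissipative solution with the given data. By Theorem \ref{thm_main1}, any such solution equals the smooth one on $[0,T]$ for every $T<T_{\max}$. The proof of \eqref{eq_holder} applies to every dissipative solution with $\sigma>0$. So $\chi$ has a representative which is continuous in $L^1$, and $\chi(T_{\max})$ is the limit of $\chi_{\Omega_t}$.
\end{proof}

\begin{remark}
The gluing in Step 4 needs only a weak limit of states. It therefore also continues the self-intersecting $H^3$ solutions of \cite{LY1} past the time of contact. Theorem \ref{thm_main1} requires more regularity than $H^3$ of the reference solution.
\end{remark}

\section{Non-uniqueness without surface tension}\label{sec5}
We prove Proposition \ref{pro_spray} by breaking a spinning ball into droplets, in the spirit of the sprays of \cite{LPS}.

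\step{Step 1. The smooth solution.}
Let $a(t)$ solve
\begin{equation*}
(1+2a^{-6})\ddot a=a^{-3}+6a^{-7}\dot a^2,\qquad a(0)=1,\quad \dot a(0)=0.
\end{equation*}
Then $\ddot a>0$, and the equation has the first integral $(1+2a^{-6})\dot a^2+a^{-2}=1$. So $a$ is global and $\dot a\le\sqrt{1-a^{-2}}$. The last inequality says that $\frac d{dt}\sqrt{a^2-1}\le1$. Hence
\begin{equation}\label{eq_a}
1<a(t)\le\sqrt{1+t^2}\quad\text{for }t>0.
\end{equation}
Write $x=(x',x_3)$, and define
\begin{gather*}
\Omega_t=\big\{a^{-2}|x'|^2+a^4x_3^2<1\big\},\qquad v=\frac{\dot a}a(x',-2x_3)+a^{-2}e_3\times x,\\
p=\frac{a\ddot a-a^{-2}}2\big(1-a^{-2}|x'|^2-a^4x_3^2\big).
\end{gather*}
The field $v$ is solenoidal and transports $\Omega_t$. The horizontal acceleration is $a^{-1}(\ddot a-a^{-3})x'$, which equals $-\nabla_{x'}p$. The vertical momentum equation reads $a^{-2}\frac{d^2}{dt^2}(a^{-2})=a\ddot a-a^{-2}$, which is the equation for $a$. So this is a smooth solution with the given data. Its pressure is initially negative.

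\step{Step 2. The second solution.}
By Vitali's theorem, cover almost all of $\Omega_0$ by disjoint balls $B(y_i,r_i)$ whose closures lie in $\Omega_0$. On each ball,
\begin{equation*}
u_0(x)=e_3\times y_i+e_3\times(x-y_i).
\end{equation*}
Let $L_ty=y+t\,e_3\times y$. For $\sigma=0$ the equations are invariant under Galilean transformations and under the scaling $(x,u)\mapsto(rx,ru)$. So the $i$th ball evolves as a smooth solution occupying $L_ty_i+r_i\Omega_t$.

The set $L_t(B(y_i,r_i))$ is a spheroid with the same centre, horizontal radius $r_i\sqrt{1+t^2}$, and vertical radius $r_i$. By \eqref{eq_a}, it contains $L_ty_i+r_i\Omega_t$. Since $L_t$ is injective, the droplets stay disjoint for all time. Their volumes and energies are conserved and summable. Adding their weak formulations gives a distributional solution with data $(\chi_{\Omega_0},u_0,0)$ and constant energy.

Some centres $y_i$ lie arbitrarily close to the pole $e_3$, and $L_t$ preserves heights. The smooth solution, however, is confined to $\{|x_3|<a(t)^{-2}\}$, and $a(t)^{-2}<1$ for $t>0$. So the two solutions differ at every positive time. \qed

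\end{document}
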